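\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[mathscr]{euscript}

\newcommand{\sK}{\mathscr{K}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\sN}{\mathscr{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\FM}{\mathrm{FM}}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Str}{Str}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Sd}{Sd}
\DeclareMathOperator{\hull}{hull}

\begin{document}

\numberwithin{equation}{section}
\newtheorem*{thm*}{Theorem}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[equation]{Remark}

\title[Coherence in all dimensions]{Iterated loop spaces, and coherence for $k$-tuply monoidal $n$-categories}
\author{Claude}
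\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an explicit, finite list of data and axioms for a $k$-tuply monoidal structure on an $n$-category, for every $n$ and every $1\leq k\leq\infty$, and prove the coherence theorem for it. The constraint cells are convex polytopes, one for each size of rectangular array with $k$ directions. In the symmetric case there is exactly one cell in each dimension, a permutohedron, so that apart from unit conditions a symmetric monoidal $n$-category has a single axiom. We show that these cells present an $E_k$ operad, and that the space of such structures on a given $n$-category is equivalent to the space of its $E_k$ structures.

There are two topological applications. Stasheff's characterization of loop spaces by associahedra extends to $k$-fold and infinite loop spaces. The fundamental $n$-groupoid of an $E_k$ space satisfies our definition for all $n$ and $k$.
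\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

A coherence theorem says that a short list of axioms captures a geometric object. For symmetric monoidal categories the axioms are Mac Lane's, and the object is the collection of symmetric groups \cite{maclane}. For braided monoidal categories it is the collection of braid groups \cite{js}. These are the fundamental groups of the spaces of unordered configurations in $\bR^\infty$ and in $\bR^2$.

One dimension higher, the lists are much longer and the theorems are harder. Gurski \cite{gurski} proved coherence for braided monoidal bicategories. Gurski and Osorno \cite{GO} proved it for symmetric monoidal bicategories, and related the sylleptic and symmetric axioms to the little cubes operads. Stenzel \cite{stenzel} has recently compared all of these structures with $E_k$ algebras in bicategories. Each of these arguments works with the particular axioms of dimension two.

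The periodic table of Baez and Dolan \cite{BD} has an entry, the $k$-tuply monoidal $n$-categories, for every $n$ and $k$. One can define these as $E_k$ algebras in $n$-categories \cite{HA}. That definition takes the conclusion of the coherence theorem as its starting point, and does not say which cells have to be constructed or which equations have to be checked. Gurski and Osorno describe what should happen for general $n$ on the assumption that an explicit definition is available \cite[\S 2.2]{GO}. The problem is to find the higher analogues of the pentagon and the hexagon, and to prove that they suffice.

For $k=1$ the answer is given by Stasheff's associahedra \cite{stasheff}. For $k\geq 2$, the construction of Boardman and Vogt \cite{BV} produces a sufficient family of coherence cells out of any given $E_k$ operad, but it uses every operation of that operad. Getzler and Jones \cite{GJ} proposed a much smaller family, the Fox--Neuwirth cells of the Fulton--MacPherson operad. Tamarkin found that these do not form a cell complex; see \cite{voronov}. Markl \cite{markl} studied the resulting difficulty at the chain level. Batanin \cite{batanin} used his higher operads to extract coherence laws for $E_k$ algebras from the same decomposition. His parameter spaces are subspaces of compactified configuration spaces, and their number grows exponentially with the dimension. For $k=2$, Salvatore \cite{salvatore2} found a different decomposition which is a cell complex.

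This paper gives a solution in closed form, using convex polytopes. We take $k$ multiplications with a common unit, and use them to multiply out a rectangular array with $k$ directions. The ways of doing so are the vertices of a polytope, and that polytope is the constraint cell belonging to the array. Its faces are found by cutting the array into blocks. The only other condition is that a slice consisting of units may be deleted.

The symmetric case, $k=\infty$, is the simplest. There is one multiplication, and the only arrays are the cubes $\{0,1\}^m$. Such a cube can be multiplied out one direction at a time in $m!$ ways. These are the vertices of the permutohedron $P_m$, so the whole structure is a sequence of maps
\[
P_m\times X^{2^m}\longrightarrow X, \qquad m\geq 1.
\]
Theorems \ref{coherence}, \ref{structures} and \ref{finite} can be summarized as follows.

\begin{thm*}
For every $1\leq k\leq\infty$, these cells present an $E_k$ operad. An $E_k$ structure on an $n$-category is equivalent to a choice of the cells of dimension at most $n$ such that the boundary of each polytope of dimension $n+1$ commutes. There are $\binom{n+k+1}{k-1}$ of these axioms when $k$ is finite, and there is one when $k=\infty$.
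\end{thm*}

Several of the ingredients are known. For $k=2$ our polytopes are the constrainahedra of Bottman and Poliakova \cite{BP}, who introduced them to describe collisions of horizontal and vertical lines, with a view to strong homotopy duoids. In general they are shuffles of associahedra in the sense of Chapoton and Pilaud \cite{CP}. The symmetric case is a nonabelian form of the cubical construction of Eilenberg and Mac Lane \cite{EM, JM}. For ordinary categories, an axiomatization of that kind is due to Elgueta \cite{elgueta}. The principle that iterated interchange forces commutativity in higher dimensions is the Eckmann--Hilton theorem of Schlank and Yanovski \cite{SY}. The idea of dividing the Fulton--MacPherson operad according to the order of coordinates comes from \cite{GJ}. What we prove is that these polytopes, in all dimensions, are a complete set of coherence laws.

The paper has three sections. The first contains the definitions, some examples, and the statements of coherence. The second gives the topological applications. The third contains the proofs, and ends by showing that no comparably short presentation of the symmetric case is possible without using the unit.

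Our proof has no step that depends on $n$. We first put every composite of constraint cells into a normal form. For finite $k$ we then view each polytope as the nonnegative part of a toric variety, and the normal forms become exactly the points of the Fulton--MacPherson operad. For $k=\infty$ we use induction on the number of variables. We take the underlying $n$-categories from an existing model, and we do not give a similar list of data for monoidal functors. Units are strict, which by Theorem \ref{structures} is no loss of generality.

\section{Background}

We fix $1\leq k\leq\infty$ throughout. Operads are symmetric, and their inputs are indexed by finite sets. They have exactly one nullary operation unless we say otherwise. We write $\sC_k$ for the little $k$-cubes operad and $N$ for the nerve of a poset.

\subsection{Definitions}

We begin with the arrays.

\medskip
\noindent\textbf{Definition.} For finite $k$, a \emph{grid} is a product $G=L_1\times\cdots\times L_k$ of nonempty finite linearly ordered sets. For $k=\infty$, it is a product $L_1\times\cdots\times L_m$ of any finite length in which each factor has one or two elements. A \emph{gap} of $G$ is a pair of consecutive elements in one of the factors. We write $E(G)$ for the set of gaps, and put $\dim G=|E(G)|-1$.
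\medskip

We identify two grids when their factors are isomorphic in the given order; for $k=\infty$ we first discard the factors with one element. These identifications are unique. There are $\binom{d+k}{k-1}$ grids of dimension $d$ for finite $k$. For $k=\infty$ the only one is $\{0,1\}^{d+1}$.

A \emph{subgrid} of $G$ is a product $H$ of nonempty subsets of the factors. It is a \emph{box} if these subsets are intervals, and then $E(H)\subseteq E(G)$. A nonempty subset $S\subseteq G$ lies in a smallest subgrid, its \emph{span}, and in a smallest box, $\hull(S)$. Each gap of a subgrid $H$ \emph{covers} the gaps of $G$ which lie between its two ends. The sets covered by the gaps of $H$ partition $E(\hull H)$.

Cutting $G$ at a nonempty set of gaps $A$ divides it into boxes, which we call \emph{blocks}. The blocks form a grid $G/A$ with $E(G/A)=A$. A \emph{transversal} for $A$ is a subgrid of $G$ which maps bijectively to $G/A$.

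\medskip
\noindent\textbf{Definition.} A \emph{weight} on $G$ is a function $w\colon E(G)\to\bR$. For a box $B$, let $M_w(B)$ be the set of gaps at which $w$ attains its maximum over $E(B)$. Put $w\leq w'$ if $M_w(B)\subseteq M_{w'}(B)$ for all boxes $B$, and let $F(G)$ be the finite poset associated with this preorder.
\medskip

One should think of a gap of greater weight as a multiplication which is performed later. The constant weights give the top element of $F(G)$, and we write $\partial F(G)$ for its complement. For nonempty $A\subseteq E(G)$, let $F_A(G)$ be the set of elements less than or equal to the indicator function of $A$. Thus $w\in F_A(G)$ if and only if $M_w(B)\subseteq A$ whenever $E(B)$ meets $A$. For such $w$ and $B$,
\begin{equation}\label{max}
M_w(B)\text{ is the set on which $w$ attains its maximum over }E(B)\cap A.
\end{equation}
The \emph{restriction} $w|_H$ to a subgrid gives each gap of $H$ the greatest weight of a gap which it covers.

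\begin{lem}\label{faces}
Let $G$ be a grid with more than one point.
\begin{enumerate}
\item[(a)] $F(G)$ is the poset of nonempty faces of the Minkowski sum
\[
P(G)=\sum_B\Delta^{E(B)}\subseteq\bR^{E(G)},
\]
a convex polytope of dimension $\dim G$. Here $B$ runs over the boxes with more than one point, and $\Delta^{E(B)}$ is the convex hull of the basis vectors indexed by $E(B)$.
\item[(b)] Restriction gives maps of posets $F(G)\to F(H)$, and is transitive.
\item[(c)] Every $w$ lies in $F_A(G)$ for $A=M_w(G)$. Hence $\partial F(G)$ is the union of the $F_A(G)$ with $A\neq E(G)$.
\item[(d)] If $w\in F_A(G)$, then $w|_T\in F(G/A)$ is the same for all transversals $T$. It is represented by the restriction of the function $w$ to $A$, and we denote it by $w/A$.
\end{enumerate}
\end{lem}

\begin{proof}
The face of $P(G)$ on which the linear functional $w$ is greatest is $\sum_B\Delta^{M_w(B)}$, and inclusions between faces of a Minkowski sum can be tested on the summands. The sum of the coordinates is constant on $P(G)$, and $\Delta^{E(G)}$ is a summand. This proves (a).

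If $B$ is a box of $H$, then $M_{w|_H}(B)$ consists of the gaps of $B$ which cover an element of $M_w(\hull B)$. This proves (b). For (c), if $E(B)$ meets $M_w(G)$ then $M_w(B)=E(B)\cap M_w(G)$. Each gap of a transversal covers exactly one element of $A$, so (d) follows from \eqref{max} and the description of restriction just given.
\end{proof}

Thus $NF(G)$ is the barycentric subdivision of $P(G)$, and $N\partial F(G)$ is its boundary sphere.

Let $\cM$ be a simplicial symmetric monoidal model category with cofibrant unit $\mathbf 1$. A \emph{pointed object} is an object $X$ with a map $e\colon\mathbf 1\to X$. We call it \emph{well pointed} if $X$ is fibrant and $e$ is a cofibration. We write $X^S$ for the tensor power indexed by a finite set $S$. Inserting $e$ gives maps $X^S\to X^R$ for $S\subseteq R$.

\medskip
\noindent\textbf{Definition.} A \emph{$k$-tuply monoidal structure} on a pointed object $X$ consists of a map of simplicial sets
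\[
m_G\colon NF(G)\longrightarrow\Map(X^G,X)
\]
for each grid $G$, subject to three conditions. We write them in terms of a simplex $w$ and an array of variables $x=(x_g)_{g\in G}$.
\begin{enumerate}
\item[(M0)] If $G$ is a point, then $m_G$ is the identity of $X$.
\item[(M1)] If $x$ is equal to $e$ outside a subgrid $H$, then $m_G(w;x)=m_H(w|_H;x|_H)$.
\item[(M2)] If $w$ lies in $NF_A(G)$, then
\[
m_G(w;x)=m_{G/A}\Big(w/A;\ \big(m_B(w|_B;x|_B)\big)_{B\in G/A}\Big).
\]
\end{enumerate}
For $k=\infty$ we call this a \emph{symmetric monoidal structure}. A \emph{structure through dimension $d$} is defined in the same way, using only the grids of dimension at most $d$.
\medskip

Condition (M2) prescribes $m_G$ on the boundary of the polytope in terms of smaller grids. We check in \S\ref{proofs} that the prescriptions on different faces agree. So $m_G$ is a cell with a given boundary, which is required by (M1) to be degenerate on arrays with a slice of units.

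Call a fibrant object $X$ \emph{$n$-truncated} if $\Map(Y,X)$ has no homotopy above degree $n$ for all cofibrant $Y$. By an \emph{$n$-category} we mean a fibrant object in Rezk's cartesian model category of weak $n$-categories \cite{rezk}. It is $n$-truncated, and any object $e$ makes it well pointed. The space $\Map(X^G,X)$ is then the $n$-groupoid of functors, natural equivalences, and higher invertible cells. Any other model with these properties would serve. For $n=1$ one can use ordinary categories, and for $n$-groupoids one can use Kan complexes.

\medskip
\noindent\textbf{Definition.} A \emph{$k$-tuply monoidal $n$-category} is an $n$-category $X$ with an object $e$ and a $k$-tuply monoidal structure through dimension $n$, which satisfies the following axiom for each grid $G$ of dimension $n+1$.

\smallskip
\noindent\textbf{Axiom for $G$:} The boundary of $P(G)$ commutes. That is, the map
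\[
S^n\cong N\partial F(G)\longrightarrow\Map(X^G,X)
\]
prescribed by (M2) is null-homotopic.

\subsection{Examples}

In these examples we describe a map from a subdivided polytope as a cell filling its boundary.

\medskip
\noindent\textbf{Example 1.} For $k=1$ a grid is a list, and $P(G)$ is an associahedron. Conditions (M1) and (M2) are the degeneracy and face conditions for an $A_\infty$ space \cite{stasheff}.

\medskip
\noindent\textbf{Example 2.} For $k=\infty$ and $G=\{0,1\}^m$, the gaps are the $m$ directions. The poset $F(G)$ consists of the ordered partitions of $\{1,\dots,m\}$, listed by decreasing weight and ordered by refinement. So $P(G)$ is a permutohedron. Restriction to a subgrid deletes directions from a partition. The first four cells are as follows.
\begin{itemize}
\item In dimension $0$ there is a multiplication $\otimes$ with unit $e$.
\item In dimension $1$ there is an equivalence
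\[
\sigma\colon(a\otimes b)\otimes(c\otimes d)\longrightarrow(a\otimes c)\otimes(b\otimes d).
\]
It is the identity when a row or a column consists of units. Putting $c=e$ gives an associator, and putting $a=d=e$ gives a braiding.
\item In dimension $2$ there is a hexagon in eight variables. Its edges are alternately $\sigma\otimes\sigma$ and an instance of $\sigma$ whose four arguments are products.
\item In dimension $3$ there is a polyhedron in sixteen variables. Four of its faces are products of two hexagons, four are hexagons whose arguments are products, and six are naturality squares for $\sigma$.
\end{itemize}
For a category, the hexagon is the only axiom; compare \cite{elgueta}. For a bicategory, the hexagon is filled by an invertible modification and the polyhedron is the only axiom.

\medskip
\noindent\textbf{Example 3.} For $k=2$ and $n=1$ there are two multiplications, two associators, and an interchange isomorphism. The grids $4\times1$ and $1\times4$ give pentagon axioms, and the grids $3\times2$ and $2\times3$ give hexagon axioms. This is essentially the description of a braiding by a second multiplication in \cite[\S5]{js}. A braided monoidal $n$-category has $n+3$ axioms.

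\begin{rem}
In (M2) the same parameter $w$ is used in several blocks at once, as in $\sigma\otimes\sigma$. A face of $P(G)$ therefore maps to a product of smaller polytopes by a partial diagonal. Diagonals of this kind are also what occurs in Tamarkin's example. They cause no difficulty here, because they are given by maps of posets.
\end{rem}

\subsection{Statements of coherence}

We state coherence in three forms. The first identifies everything that can be built from the constraint cells.

\medskip
\noindent\textbf{Definition.} Let $\sK_k$ be the operad in simplicial sets generated by a nullary operation $e$ and maps $m_G\colon NF(G)\to\sK_k(G)$, subject to (M0)--(M2). Let $\sK_k^d$ be defined in the same way from the grids of dimension at most $d$.

\begin{thm}\label{coherence}
The operad $|\sK_k|$ is connected to $\sC_k$ by a zigzag of weak equivalences of operads, and the symmetric groups act freely on it. In particular, every space $\sK_\infty(r)$ is contractible. For $d\geq0$, the map $\sK_k^d(r)\to\sK_k(r)$ is a $d$-connected inclusion.
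\end{thm}

The formal composites in $r$ variables of the data of a $k$-tuply monoidal $n$-category, taken modulo its axioms, form the fundamental $n$-groupoid of $\sK_k^{n+1}(r)$. The theorem identifies this $n$-groupoid.

\begin{cor}
The $n$-groupoid of formal constraint cells in $r$ variables is equivalent to the fundamental $n$-groupoid of the space of configurations of $r$ labelled points in $\bR^k$. In the symmetric case it is contractible, so every formal diagram commutes. The free symmetric structure on one object, $\coprod_r\sK_\infty(r)/\Sigma_r$, is equivalent to the disjoint union of the symmetric groups.
\end{cor}

The second form says that our structures are neither more nor less general than $E_k$ structures, even when the underlying object is held fixed. For well pointed $X$, let $\End_*(X)$ be the operad of those maps $X^R\to X$ which preserve $e$. The \emph{space of $E_k$ structures} on $X$ is the derived space of operad maps from the singular complex of $\sC_k$ to $\End_*(X)$. Let $\Str_k(X)$ be the simplicial set of $k$-tuply monoidal structures. Its $q$-simplices are the families of maps $\Delta^q\times NF(G)\to\Map(X^G,X)$ satisfying (M0)--(M2). Define $\Str_k^d(X)$ likewise for structures through dimension $d$.

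\begin{thm}\label{structures}
If $X$ is well pointed, then $\Str_k(X)$ is weakly equivalent to the space of $E_k$ structures on $X$.
\end{thm}

The third form says that the finite definition is complete.

\begin{thm}\label{finite}
Let $X$ be well pointed and $n$-truncated, with $n\geq0$. Then $\Str_k(X)\to\Str_k^n(X)$ is a trivial Kan fibration onto the union of those components on which the axioms for all grids of dimension $n+1$ hold.
\end{thm}

\section{Topological applications}

We now apply these theorems to spaces. The first application goes from constraint cells to deloopings, and the second from operad actions to constraint cells.

\subsection{Recognizing iterated loop spaces}

Identify $P(G)$ with $|NF(G)|$, so that the maps $w\mapsto w|_H$ and $w\mapsto w/A$ become piecewise linear maps between polytopes.

\begin{thm}
Let $X$ be a CW complex with a base vertex $e$, and let $1\leq k\leq\infty$. Then $X$ is weakly equivalent, as a pointed space, to a $k$-fold loop space if and only if there are maps
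\[
m_G\colon P(G)\times X^G\longrightarrow X
\]
which satisfy \textup{(M0)--(M2)} and make $\pi_0X$ a group. In particular, infinite loop spaces are characterized by one map $P_m\times X^{2^m}\to X$ for each permutohedron $P_m$.
\end{thm}

\begin{proof}
The space $X$ is a well pointed object in compactly generated spaces, and the maps $m_G$ are adjoint to a $k$-tuply monoidal structure. By Theorem \ref{structures}, such maps exist if and only if $X$ has an $E_k$ structure for which $\pi_0X$ is a group. By the recognition principle, this holds if and only if $X$ is equivalent to a $k$-fold loop space \cite{BV, may}, \cite[\S5.2.6]{HA}.
\end{proof}

\subsection{Fundamental $n$-groupoids of $E_k$ spaces}

As a model for the fundamental $n$-groupoid of a space $Y$ we take the Kan complex $\Pi_nY=\operatorname{cosk}_{n+1}\operatorname{Sing}Y$. The functor $\Pi_n$ preserves finite products. The next theorem gives, for our definition, the general pattern anticipated in \cite[\S2.2]{GO}.

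\begin{thm}
Let $Y$ be a $\sC_k$-algebra. Then $\Pi_nY$ is a $k$-tuply monoidal $n$-groupoid, with a structure which is determined by the action up to a contractible space of choices. If $k\geq n+2$, then it is a symmetric monoidal $n$-groupoid.
\end{thm}

\begin{proof}
The operad $\Pi_n\sC_k$ acts on $\Pi_nY$, and receives a map from $\operatorname{Sing}\sC_k$. This gives an $E_k$ structure, to which we apply Theorems \ref{structures} and \ref{finite}. The spaces $\sC_k(r)$ are $(k-2)$-connected. So for $k\geq n+2$ the spaces of $\Pi_n\sC_k$ are contractible, and its action gives an $E_\infty$ structure.
\end{proof}

No separate calculation is needed for $k=n+1$, the case which requires explicit homotopies in \cite{GO}.

\section{Proof of coherence}

We first find normal forms for the operations of $\sK_k$. We then treat finite and infinite $k$ separately, and deduce the three theorems.

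\subsection{Normal forms}

It will be useful to allow other parameter spaces in place of the subdivided polytopes.

\medskip
\noindent\textbf{Definition.} A \emph{parameter system} $Z$ consists of
\begin{itemize}
\item a set $Z(G)$ for each grid, which has one element when $G$ is a point,
\item functorial restriction maps $z\mapsto z|_H$ for subgrids, and
\item \emph{carrier} maps $c\colon Z(G)\to F(G)$ which commute with restriction.
\end{itemize}
We put $Z_A(G)=c^{-1}F_A(G)$. For $z\in Z_A(G)$, we require that $z|_T\in Z(G/A)$ be the same for all transversals $T$, and we denote it by $z/A$. An element $z$ is \emph{interior} if $c(z)$ is the top element. The remaining elements form $\partial Z(G)$.
\medskip

By Lemma \ref{faces}, the $q$-simplices of the $NF(G)$ form a parameter system for each $q$. The carrier of $w_0\leq\cdots\leq w_q$ is $w_q$.

Let $\sO_Z$ be the operad in sets generated by $e$ and operations $m_G(z)$ for $z\in Z(G)$, subject to (M0)--(M2). For $S\subseteq G$, let $m_G(z;S)\in\sO_Z(S)$ be the result of inserting $e$ outside $S$. We call this operation \emph{basic} if $G$ is not a point, $S$ spans $G$, and $z$ is interior. In that case $|S|\geq2$.

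\begin{prop}\label{normal}
The only nullary operation of $\sO_Z$ is $e$. In positive arities, $\sO_Z$ is the free operad with one generator for each basic triple $(G,S,z)$. The same holds when only grids of dimension at most $d$ are used.
\end{prop}

\begin{proof}
Applying (M1) with $H$ a point shows that $m_G(z;\varnothing)=e$, and that $m_G(z;S)$ is the identity when $|S|=1$. Hence every operation other than $e$ and the identity is a composite of operations $m_G(z;S)$ with $|S|\geq2$. If $S$ does not span $G$, apply (M1). If $z$ is not interior, apply (M2) with $A=M_{c(z)}(G)$. In either case only grids with fewer gaps appear, so by induction the basic operations generate.

To show that distinct trees of basic operations have distinct composites, we map $\sO_Z$ to another operad. A \emph{shape} on a finite set $S$ is a triple $(G,u,z)$ in which $G$ is not a point, $u\colon S\to G$ is a function whose image spans $G$, and $z\in Z(G)$ is interior. Let $\Sh(S)$ be the set of shapes. Shapes can be pulled back along surjections. Put
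\[
\sN(R)=\prod_{S\subseteq R,\ |S|\geq2}\Sh(S).
\]
Given a function $\pi\colon R\to R'$ and elements $o\in\sN(R')$ and $o_i\in\sN(\pi^{-1}i)$, define their composite by
\begin{equation}\label{composition}
\big(o\circ(o_i)\big)_S=
\begin{cases}
(o_i)_S&\text{if }\pi(S)=\{i\},\\
\pi^*\big(o_{\pi(S)}\big)&\text{if }|\pi(S)|\geq2.
\end{cases}
\end{equation}
This makes $\sN$ an operad: in any iterated composite, the $S$-coordinate is read from the vertex at which the paths from $S$ to the root first all meet.

We define $\phi(m_G(z))\in\sN(G)$ as follows. Let $w=c(z)$. Given $S\subseteq G$ with $|S|\geq 2$, let $H$ be its span, let $D=M_{w|_H}(H)$, and put
\[
\phi(m_G(z))_S=\big(H/D,\ S\to H/D,\ (z|_H)/D\big).
\]
This is a shape by Lemma \ref{faces}(c) and (d). It has the following equivalent description. Let $M=M_w(\hull S)$. Then $H/D$ is the image of $H$ in $G/M$, and the parameter is $z|_{T_0}$ for any subgrid $T_0\subseteq H$ which maps bijectively to that image.

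We check the relations. Relation (M0) holds because $\sN$ has only one unary operation. Relation (M1) holds because the $S$-coordinate depends only on the restriction of $z$ to the span of $S$.

For (M2), let $z\in Z_A(G)$ and let $\pi\colon G\to G/A$ be the projection. If $S$ lies in one block, the two sides have the same $S$-coordinate for the reason just given. Otherwise choose a subgrid $T\subseteq H$ which maps bijectively to $\pi(H)$, the span of $\pi(S)$. Since $T$ extends to a transversal for $A$, we have $z|_T=(z/A)|_{\pi(H)}$. The boxes $\hull H$ and $\hull T$ contain the same gaps of $A$, and contain at least one. By \eqref{max},
\[
M_w(\hull T)=M_w(\hull H)=M\subseteq A.
\]
It follows that $G\to G/M$ factors through $\pi$, so $T$ and $H$ have the same image in $G/M$. This image is the grid of the $S$-coordinate on both sides of (M2), with the same function from $S$. Choosing $T_0$ inside $T$ shows that the two parameters are both $z|_{T_0}$.

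We therefore have a map of operads $\phi\colon\sO_Z\to\sN$. Consider a tree of basic operations with leaves $R$, whose root is labelled $(G,S,z)$. The $R$-coordinate of its image is $(G,R\to S\subseteq G,z)$. This determines the label of the root and the sets of leaves above its inputs. The coordinates indexed by subsets of those sets give the images of the subtrees. By induction on $|R|$, the image determines the tree.

Subgrids and quotients of $G$ have dimension at most $\dim G$, so the argument applies unchanged when the dimension is bounded.
\end{proof}

We now group the normal forms into cells. Let $|R|\geq2$. A \emph{type} $\tau$ is a rooted tree with leaves $R$ in which each vertex $v$ has a grid $G_v$, not a point, and a bijection from its inputs to a subset $S_v$ spanning $G_v$. Composition gives a map
\[
\chi_\tau\colon Z_\tau=\prod_vZ(G_v)\longrightarrow\sO_Z(R).
\]
Let $\partial Z_\tau$ be the subset on which some coordinate is not interior. We say that $\tau'$ \emph{precedes} $\tau$ if it has more vertices, or has the same number of vertices and fewer gaps in total. Since a type has fewer than $|R|$ vertices, this relation is well founded.

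\begin{lem}\label{cells}
The maps $\chi_\tau$ give a bijection $\coprod_\tau(Z_\tau\smallsetminus\partial Z_\tau)\to\sO_Z(R)$. On the subset of $Z_\tau$ where $z_v\in Z_A(G_v)$, with $A\neq E(G_v)$, we have $\chi_\tau=\chi_{\tau'}g$. Here $\tau'$ precedes $\tau$, the coordinates of $g$ are restriction maps, and both depend only on $(\tau,v,A)$.
\end{lem}

\begin{proof}
The first statement is Proposition \ref{normal}. For the second, apply (M2) at $v$ and then (M1) in each block. The grid at $v$ becomes $G_v/A$, which is spanned by the image of $S_v$. Each block containing at least two points of $S_v$ contributes a new vertex, whose grid is the span of those points. If there is no such block, then the number of vertices is unchanged and the number of gaps has decreased.
\end{proof}

\begin{cor}\label{cofibrant}
\leavevmode
\begin{enumerate}
\item[(a)] The symmetric groups act freely on $\sK_k$, and $\sK_k^d(R)\to\sK_k(R)$ is a $d$-connected inclusion.
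\item[(b)] The part of $\sK_k$ of positive arity is obtained from the trivial operad by freely attaching cells.
\end{enumerate}
\end{cor}

\begin{proof}
We apply the preceding results in each simplicial degree. Freeness of the actions and injectivity follow from Proposition \ref{normal}. By Lemma \ref{cells}, $\sK_k(R)$ is built by successively attaching the balls $\prod_vNF(G_v)$ along their boundaries. Those which do not belong to $\sK_k^d(R)$ have dimension greater than $d$. This proves (a).

For (b), order the pairs $(G,S)$, with $S$ spanning $G$ and $|S|\geq 2$, first by $|S|$ and then by $\dim G$. If $w$ is a simplex of $N\partial F(G)$, then $m_G(w;S)$ is a composite of basic operations belonging to earlier pairs. By Proposition \ref{normal}, adjoining the pair $(G,S)$ is the free attachment of the ball $NF(G)$ along its boundary, in arity $S$.
\end{proof}

\subsection{Grids in Euclidean space}

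In this subsection $k$ is finite, so there are finitely many types for each $R$. Call a parameter system \emph{cellular} if each $Z(G)$ is a finite CW complex, each $Z_A(G)$ is a subcomplex, and the restriction maps are continuous. We then give $\sO_Z(R)$ the quotient topology from $\coprod_\tau Z_\tau$.

By Lemma \ref{cells}, this space is built by successively attaching the $Z_\tau$ along continuous maps from $\partial Z_\tau$. In particular it is compact Hausdorff. Composition and insertion of $e$ lift to continuous maps between products of the $Z_\tau$, so $\sO_Z$ is a topological operad. For the system $G\mapsto|NF(G)|$ it is $|\sK_k|$, because realization preserves colimits and finite products.

\begin{lem}\label{compare}
Let $Z$ and $Z'$ be cellular systems. Suppose given continuous maps $Z(G)\to Z'(G)$ which commute with restriction and send each $Z_A(G)$ into $Z'_A(G)$. If these maps and the maps $\partial Z(G)\to\partial Z'(G)$ are homotopy equivalences, then they induce a weak equivalence of operads $\sO_Z\to\sO_{Z'}$.
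\end{lem}

\begin{proof}
The relations (M0)--(M2) are preserved, so there is a map of operads which commutes with the $\chi_\tau$. The gluing lemma for homotopy equivalences shows that $\partial Z_\tau\to\partial Z'_\tau$ is an equivalence, as is $Z_\tau\to Z'_\tau$. Applying the gluing lemma once for each type gives the result.
\end{proof}

The system which we compare with $|NF|$ consists of actual rectangular arrays of points in $\bR^k$, together with their degenerations. Such an array is specified by giving each gap a length.

\medskip
\noindent\textbf{Definition.} Let $C(G)$ be the closure of the image of
\[
(0,\infty)^{E(G)}\longrightarrow\prod_B\Delta^{E(B)},\qquad
\ell\longmapsto\bigg(\frac{\ell|_{E(B)}}{\sum_{a\in E(B)}\ell_a}\bigg)_B,
\]
where $B$ runs over the boxes with more than one point.

\begin{lem}
The map $x\mapsto\sum_Bx_B$ is a homeomorphism $C(G)\to P(G)$. It sends $x$ to the relative interior of the face $w$ if and only if each $x_B$ has support $M_w(B)$. With this $w$ as the carrier of $x$, the spaces $C(G)$ form a cellular parameter system.
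\end{lem}

\begin{proof}
We use the theorem on the algebraic moment map \cite[\S4.2]{fulton}, \cite{sottile}. Given a finite family of lattice points $p_j$, let $V$ be the closure, in the simplex with one vertex for each $j$, of the set of points $[\ell^{p_j}]_j$ with $\ell$ positive. The theorem states that $t\mapsto\sum_jt_jp_j$ is a homeomorphism from $V$ to the convex hull of the $p_j$. Moreover, $t$ maps to the relative interior of a face exactly when its support is the set of $j$ with $p_j$ in that face.

Take as the $p_j$ all sums of one vertex from each $\Delta^{E(B)}$. The Segre embedding identifies $C(G)$ with $V$, and identifies our map with the moment map. This proves the first two statements.

Restriction to a subgrid $H$ is defined by adding lengths. For a box $B$ of $H$, the coordinate $(x|_H)_B$ assigns to a gap the sum of $x_{\hull B}$ over the gaps which it covers. This is continuous and functorial. It commutes with carriers by the description of supports.

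It remains to consider transversals. For boxes $B\subseteq B'$, the restriction of $x_{B'}$ to $E(B)$ is a multiple of $x_B$, since this is a closed condition which holds on a dense subset. In particular,
\begin{equation}\label{proportional}
x_B=x_{B'}\quad\text{whenever the support of $x_{B'}$ lies in $E(B)$.}
\end{equation}
Let $x\in C_A(G)$. Take a box of $G/A$ with more than one point, and let $B'$ be its preimage in $G$. The support of $x_{B'}$ lies in $A$. For any transversal $T$, the box $\hull(T\cap B')$ contains all the gaps of $B'$ which lie in $A$. By \eqref{proportional}, the corresponding coordinate of $x|_T$ is $x_{B'}$, which does not depend on $T$.
\end{proof}

We recall the Fulton--MacPherson operad \cite[\S3]{GJ}. For $|S|\geq2$, let $U(S)$ be the sphere of nonconstant functions $S\to\bR^k$ modulo translation and positive scaling. Then $\FM_k(R)$ is the closure in $\prod_{S\subseteq R,\,|S|\geq 2}U(S)$ of the image of the space of injections $R\to\bR^k$. These spaces form an operad under formula \eqref{composition}. This operad, including its nullary operation, is connected to $\sC_k$ by weak equivalences \cite{salvatore}, \cite[Chapter 5]{LV}.

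\begin{thm}\label{fm}
There is an isomorphism of topological operads $\sO_C\cong\FM_k$. In other words, $\FM_k$ is generated by the polytopes $C(G)$ and the unit, subject only to \textup{(M0)--(M2)}.
\end{thm}

\begin{proof}
An interior point of $C(G)$ is an assignment of positive lengths to the gaps, up to scale. A nonconstant function $S\to\bR^k$ determines a grid, whose $i$th factor is the set of values of the $i$th coordinate, together with such lengths. This gives a bijection $U(S)\cong\Sh(S)$ which is compatible with pullback. The proof of Proposition \ref{normal} therefore gives an injective map of operads
\[
\phi\colon\sO_C(R)\longrightarrow\prod_{S\subseteq R,\ |S|\geq 2}U(S).
\]

By \eqref{proportional}, $\phi(m_G(x))_S$ is the function $S\to\bR^k$ obtained by giving the gaps of $\hull S$ the lengths $x_{\hull S}$, some of which may be zero. This depends continuously on $x$, so $\phi$ is continuous.

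The basic operations map exactly to the injective configurations. The image of $\phi$ lies in $\FM_k$ because the basic operations generate. It is all of $\FM_k$ because it is compact and contains the injective configurations. Thus $\phi$ is a continuous bijection between compact Hausdorff spaces.
\end{proof}

\begin{prop}\label{finitek}
For finite $k$, there are weak equivalences of operads $|\sK_k|\leftarrow\sO_Z\to\FM_k$ for a suitable cellular system $Z$.
\end{prop}

\begin{proof}
For $w\in F(G)$, let $C_w\subseteq C(G)$ be the corresponding closed face. Put
\[
Z(G)=\bigcup_{w_0<\cdots<w_q}C_{w_0}\times[w_0,\dots,w_q]\ \subseteq\ C(G)\times|NF(G)|,
\]
where the second factor denotes a closed simplex. Define restriction in each coordinate, and let the carrier of $(x,y)$ be the carrier of $y$. Then $c(x)\leq c(y)$. So both projections preserve the subspaces indexed by $A$, and $Z$ is a cellular system.

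The spaces $Z(G)$ and $\partial Z(G)$ are the homotopy colimits of $w\mapsto C_w$ over $F(G)$ and over $\partial F(G)$. Their projections to $|NF(G)|$ and $|N\partial F(G)|$ are equivalences because the faces are contractible. Their projections to $C(G)$ and $\partial C(G)$ are equivalences because a regular cell complex is the homotopy colimit of its closed cells. Now apply Lemma \ref{compare} and Theorem \ref{fm}.
\end{proof}

\subsection{The symmetric case}

In this subsection $k=\infty$. Write $F_m=F(\{0,1\}^m)$ for the poset of ordered partitions. Let $D_m$ be the poset of nonempty subsets of $\{1,\dots,m\}$, and let $\partial D_m$ consist of the proper ones. Taking the first part of a partition gives a map of posets
\[
\mu\colon F_m\longrightarrow D_m,\qquad\mu(w)=M_w(\{0,1\}^m).
\]

\begin{lem}\label{firstpart}
The maps $NF_m\to ND_m$ and $N\partial F_m\to N\partial D_m$ induced by $\mu$ are weak equivalences.
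\end{lem}

\begin{proof}
Both $F_m$ and $D_m$ have top elements. For the boundaries we use Quillen's Theorem A. Given $A\in\partial D_m$, consider the poset of those $w\in\partial F_m$ whose first part contains $A$. Let $\rho(w)$ consist of $A$ followed by the restriction of $w$ to the complement of $A$. Then $\rho$ is an order-preserving map from this poset to itself, and $w\geq\rho(w)\leq(A,A^c)$. The poset is therefore contractible.
\end{proof}

For $|R|\geq2$, let $W(R)$ be the nerve of the indiscrete groupoid on the set of nonconstant functions $R\to\{0,1\}$. An $(m-1)$-simplex of $W(R)$ is a function $u\colon R\to\{0,1\}^m$ whose image spans, and the face maps delete coordinates. Let $\Sd W(R)$ be the subdivision of the underlying semisimplicial set. It is obtained by gluing one copy of $ND_m$ for each such $u$, degenerate or not. Its realization is the fat realization of $W(R)$, so it is contractible.

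\begin{prop}\label{symmetric}
Every $\sK_\infty(R)$ is contractible.
\end{prop}

\begin{proof}
This space is a point when $|R|\leq1$, and we use induction on $|R|$. For an $(m-1)$-simplex $u$ of $W(R)$, put
\[
K_u=\prod_{g\in u(R)}\sK_\infty(u^{-1}g).
\]
The fibres of $u$ are proper subsets of $R$, so $K_u$ is contractible. Composition with the cell of the cube $\{0,1\}^m$ gives a map
\[
\chi_u\colon NF_m\times K_u\longrightarrow\sK_\infty(R).
\]
By Proposition \ref{normal}, every simplex of $\sK_\infty(R)$ is uniquely of the form $\chi_u(w,y)$ with $w$ interior. Let $\theta$ send this simplex to the simplex $\mu(w)$ in the copy of $ND_m$ indexed by $u$.

Suppose instead that $w=(w_0\leq\cdots\leq w_q)$ is not interior, and put $A=\mu(w_q)$. Then (M2) gives
\[
\chi_u(w,y)=\chi_{u_A}(w/A,y')
\]
for some $y'$, where $u_A$ is the face of $u$ with coordinates $A$. By Lemma \ref{faces}(d), $w/A$ is interior, and $\mu(w_i/A)=\mu(w_i)$ as subsets of $A$. Hence the formula defining $\theta\chi_u(w,y)$ is valid for all $w$. It follows that $\theta\colon\sK_\infty(R)\to\Sd W(R)$ is a simplicial map.

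Filter both sides by $m$. The calculation above shows that the $m$th stage of the source is obtained from the previous one by attaching the $NF_m\times K_u$ along $N\partial F_m\times K_u$. The $m$th stage of the target is obtained by attaching the corresponding copies of $ND_m$ along $N\partial D_m$. On these pieces and their boundaries, $\theta$ is a weak equivalence by Lemma \ref{firstpart} and the contractibility of $K_u$. By the gluing lemma it is a weak equivalence on each stage, and hence on the union.
\end{proof}

\subsection{Proofs of the coherence theorems}\label{proofs}

The first theorem is now a matter of collecting results.

\begin{proof}[Proof of Theorem \ref{coherence}]
For finite $k$, the comparison with $\sC_k$ follows from Proposition \ref{finitek}. For $k=\infty$, Proposition \ref{symmetric} shows that both projections from $|\sK_\infty|\times\sC_\infty$ are weak equivalences. The other statements are Corollary \ref{cofibrant}(a).
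\end{proof}

For the other two theorems, let $X$ be well pointed. The latching maps of the cube $S\mapsto X^S$ of subsets of a finite set $R$ are iterated pushout-products of $e$, and so are cofibrations. Consequently, if $\mathcal S$ is a nonempty family of subsets of $R$ which is closed under taking subsets, then
\begin{equation}\label{wedge}
\operatorname*{colim}_{S\in\mathcal S}X^S\longrightarrow X^R
\end{equation}
is a cofibration between cofibrant objects.

\begin{proof}[Proof of Theorem \ref{structures}]
We use Fresse's Reedy model structure on simplicial operads with exactly one nullary operation \cite[\S II.8.4]{fresse}. Its weak equivalences are defined aritywise. An operad is cofibrant if its part of positive arity is cofibrant in the projective model structure. An operad $\sO$ is fibrant if the maps $\sO(R)\to\lim_{S\subsetneq R}\sO(S)$ are Kan fibrations. Derived mapping spaces in this model category agree with those in the category of all operads \cite{FTW}.

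The operad $\sK_k$ is cofibrant by Corollary \ref{cofibrant}(b), and $\End_*(X)$ is fibrant by \eqref{wedge}. The aritywise cotensors $\End_*(X)^{\Delta^q}$ form a simplicial frame on it. So the derived mapping space has as its $q$-simplices the operad maps $\sK_k\to\End_*(X)^{\Delta^q}$. By the presentation of $\sK_k$, these are the $q$-simplices of $\Str_k(X)$. Theorem \ref{coherence} allows us to replace $\sK_k$ by $\operatorname{Sing}\sC_k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{finite}]
Let $G$ have dimension $d\geq0$. Let $\partial X^G$ be the colimit in \eqref{wedge} for the family of subsets which lie in a proper subgrid. Restriction is then a Kan fibration between $n$-types
\[
p\colon\Map(X^G,X)\longrightarrow\Map(\partial X^G,X).
\]
Given a structure through dimension $d-1$, condition (M2) prescribes $m_G$ on $N\partial F(G)$, and (M1) prescribes $pm_G$ on $NF(G)$. Wherever two prescriptions overlap, they are given by operations of $\sK_k^{d-1}$ which become equal in $\sK_k$. By Proposition \ref{normal} these operations are already equal in $\sK_k^{d-1}$. We thus have a commutative square
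\[
\begin{array}{ccc}
N\partial F(G)&\longrightarrow&\Map(X^G,X)\\
\big\downarrow&&\big\downarrow{\scriptstyle p}\\
NF(G)&\longrightarrow&\Map(\partial X^G,X),
\end{array}
\]
and a choice of $m_G$ is precisely a lift in it. The same holds for families of structures. It follows that $\Str_k^d(X)\to\Str_k^{d-1}(X)$ is a Kan fibration, whose fibres are the products of these spaces of lifts over the grids of dimension $d$.

The left-hand map is the inclusion of the boundary of a $d$-ball. The space of lifts is therefore equivalent to the space of extensions over the ball of a map $S^{d-1}\to\Phi$, where $\Phi$ is a fibre of $p$ and so is an $n$-type. This space is contractible for $d\geq n+2$. For $d=n+1$ it is contractible if $S^n\to\Phi$ is null-homotopic, and is empty otherwise.

The base of $p$ has trivial $\pi_{n+1}$, so $\Phi\to\Map(X^G,X)$ is injective on $\pi_n$ at every base point. Hence $S^n\to\Phi$ is null-homotopic exactly when the axiom for $G$ holds. Since $\Str_k(X)$ is the limit of the tower of the $\Str_k^d(X)$, the theorem follows.
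\end{proof}

\subsection{The role of the unit}

Each of our cells gives rise to many others by the insertion of units, as $\sigma$ gives both the associator and the braiding. We finish by showing that a short list is impossible without this device. Let $\mathcal A_j$ be the part of degree $j$ of the mod $2$ Steenrod algebra. Its dimension is the number of partitions of $j$ into parts of the form $2^i-1$, which grows faster than any polynomial in $j$.

\begin{prop}
Let $\sO$ be a simplicial operad with no nullary operations, obtained from the trivial operad by freely attaching cells of arity at least two. If $\sO(r)$ is contractible for all $r\geq1$, then at least $\dim\mathcal A_{d+1}$ of these cells have dimension $d$.
\end{prop}

\begin{proof}
For $r\geq2$, let $I_r\sO$ be obtained from $\sO(r)$ by collapsing the decomposable operations to a base point and dividing by $\Sigma_r$. This is a left Quillen functor on operads which are trivial in arities below two. Indeed, its right adjoint places a pointed simplicial set in arity $r$ and a point in every other positive arity. Both $\sO$ and the positive part of $\sK_\infty$ are cofibrant replacements of the terminal such operad, so $I_r\sO\simeq I_r\sK_\infty$. Since $\bigvee_rI_r\sO$ has one cell for each cell attached in building $\sO$, it suffices to bound the mod $2$ homology of $\bigvee_rI_r\sK_\infty$ from below.

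A normal form $\chi_u(w,y)$ is decomposable exactly when $u$ is not injective. Let $W'(r)\subseteq W(r)$ consist of these $u$. The proof of Proposition \ref{symmetric} shows that $\theta$ restricts to a weak equivalence from the decomposables to $\Sd W'(r)$. The map $\theta$ is equivariant, and $\Sigma_r$ acts freely outside these subcomplexes. So $I_r\sK_\infty$ has the homology of $(W(r)/W'(r))/\Sigma_r$.

Now consider the cubical complex $Q(\mathbb Z/2)$ of \cite{EM}; see also \cite{JM}. It computes the stable homology of the Eilenberg--Mac Lane spaces of $\mathbb Z/2$, so its mod $2$ homology is dual to the Steenrod algebra. In degree $m\geq1$ it has a basis consisting of the functions $\{0,1\}^m\to\mathbb Z/2$ whose support spans and does not lie in a diagonal $\{g_i=g_{i+1}\}$. The differential has three terms for each direction: the sum along that direction, and the restrictions to the two opposite faces.

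Filter this complex by the size $r$ of the support. The restrictions lower the filtration, and the sum preserves it only when the projection is injective on the support. For $r\geq 2$, the $r$th graded piece is therefore the reduced normalized chain complex of $(W(r)/W'(r))/\Sigma_r$, shifted up by one. The piece with $r=1$ lies in degree zero. Hence
\[
\dim\mathcal A_{d+1}\leq\sum_{r\geq2}\dim\widetilde H_d(I_r\sK_\infty;\mathbb Z/2).\qedhere
\]
\end{proof}

\end{document}
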